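# A dimension-free Komlós–Major–Tusnády theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the partial sums of independent, centred random vectors of Euclidean norm at most one with Gaussian partial sums so that the error is $O(\log n)$ in every direction. The constant is absolute, the tails are exponential, and nothing is assumed about the dimension or the covariances. For a single sum the error is $O(1)$. It follows that the empirical distribution process of any law on $\mathbb R^d$ can be coupled with a Brownian bridge at rate $(\log n)^d/\sqrt n$. This extends the theorems of Komlós, Major and Tusnády ($d=1$) and Tusnády ($d=2$, uniform law) to all dimensions and all laws. We also determine, up to logarithms, the worst-case coupling error for every finite class of functions, and the optimal rate for VC-type classes.

## 1. Introduction

Fang and Koike [FK] used Stein's method to compare the probabilities that a high-dimensional sum and its Gaussian counterpart assign to rectangles. That problem is now settled up to logarithms, for arbitrary covariance [CCKK, LM].

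A stronger question lies behind it: how close can the sum and the Gaussian be made on one probability space? A coupling transfers every Lipschitz statistic at once. The theory for maxima and rectangles was developed partly because the available couplings deteriorate quickly with the dimension [CCK]. We answer the coupling question for bounded summands.

Throughout, $|\cdot|$ is the Euclidean norm, $|\cdot|_\infty$ the maximum norm, $\|\cdot\|$ the operator norm, and $\|\cdot\|_p$ the $L^p$ norm of a random variable. We always take $p\ge2$ and $x\geq0$ in moment and tail bounds. Constants $C,c>0$ are absolute unless a subscript shows otherwise.

### 1.1 Results

**Theorem 1.** Let $X_1,\dots,X_n$ be independent centred random vectors in $\mathbb R^D$ with $|X_i|\le1$, and let $S_k=\sum_{i\le k}X_i$.

(a) They can be coupled with independent $Z_i\sim N(0,\operatorname{Cov}X_i)$ so that, with $G_k=\sum_{i\le k}Z_i$, for all unit vectors $u$, all $k\le n$ and all $p$,
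$$\|\langle u,S_k-G_k\rangle\|_p\le C\Big(p+\sqrt{p\log(2+\operatorname{Var}\langle u,S_k\rangle)}\Big).$$
In particular, for every unit vector $u$,
$$\mathbb P\Big(\max_{k\le n}|\langle u,S_k-G_k\rangle|>C(\log 2n+x)\Big)\le e^{-x}.\tag{1}$$

(b) $S_n$ can be coupled with $G\sim N(0,\operatorname{Cov}S_n)$ so that $\|\langle u,S_n-G\rangle\|_p\le Cp$ for all unit vectors $u$ and all $p$.

In each part, one coupling serves all directions. The order $\log n$ in (1) is optimal already for $D=1$ [KMT].

Next let $F$ be a distribution function on $\mathbb R^d$, and let $F_k$ be the empirical distribution function of the first $k$ terms of an i.i.d. sample. An *$F$-bridge* is a centred Gaussian process with covariance $F(s\wedge t)-F(s)F(t)$.

**Theorem 2.** Let $d\geq1$, $n\ge2$, and let $F$ be arbitrary.

(a) The sample can be coupled with an $F$-bridge $\mathbb B$ so that
$$\mathbb P\Big(\sup_t|n(F_n-F)(t)-\sqrt n\,\mathbb B(t)|>C_d(\log n)^{d-1}(\log n+x)\Big)\le e^{-x}.$$

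(b) It can be coupled with independent $F$-bridges $\mathbb B_1,\dots,\mathbb B_n$ so that
$$\mathbb P\Big(\max_{k\le n}\sup_t\Big|k(F_k-F)(t)-\sum_{i\le k}\mathbb B_i(t)\Big|>C_d(\log n)^{d}(\log n+x)\Big)\le e^{-x}.$$

For a class $\mathcal F$ of bounded measurable functions on a space $\mathcal Y$, let $\gamma_2(\mathcal F)$ be the infimum of $\sup_f|u_f|\cdot\sup_y|\Phi(y)|$ over Hilbert space factorizations $f(y)=\langle u_f,\Phi(y)\rangle$.

**Theorem 3.** Let $\mathcal F$ have $N$ elements, let $Y_1,\dots,Y_n$ be independent, and put $S(f)=\sum_i(f(Y_i)-\mathbb Ef(Y_i))$. Then $S$ can be coupled with a centred Gaussian vector $G$ of the same covariance so that
$$\mathbb P\big(|S-G|_\infty>C\gamma_2(\mathcal F)(\log 2N+x)\big)\le e^{-x}.$$

Conversely, let $\mathcal Y$ be finite, and subtract constants so that all $f\in\mathcal F$ vanish at one point. There is a law on $\mathcal Y$ such that, for i.i.d. samples and all large $n$, every coupling has $|S-G|_\infty\ge c\gamma_2(\mathcal F)/\log 2N$ with probability at least $1/2$.

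For example, take the normalized sum $W=n^{-1/2}\sum X_i$ studied in [FK], with $X_i\in[-1,1]^D$. It can be coupled with its Gaussian counterpart $Z$ so that
$$\mathbb E|W-Z|_\infty\le C\sqrt{D/n}\,\log 2D .\tag{2}$$
For $D\le n$ this is optimal up to the logarithm (Section 7.4).

**Theorem 4.** Let $\mathcal F$ be a countable class with $|f|\le1$. Suppose its $L^2(Q)$ covering numbers are at most $(A/\varepsilon)^\nu$ for all probability measures $Q$ and all $\varepsilon\le1$. For every law $P$ and $n\ge2$, the empirical process $\alpha_n=\sqrt n(P_n-P)$ can be coupled with its Gaussian limit $G_P$ so that
$$\mathbb E\sup_{f\in\mathcal F}|\alpha_n(f)-G_P(f)|\le C_{A,\nu}\begin{cases}n^{-1/\nu}(\log n)^{1/2+1/\nu},&\nu>2,\\ n^{-1/2}\log n,&\nu<2.\end{cases}$$
For $\nu>2$ the exponent $1/\nu$ cannot be improved.

### 1.2 The best previous results

**Partial sums.** For $D=1$, (1) is due to Komlós, Major and Tusnády [KMT] in the i.i.d. case and to Sakhanenko [S] in general. Einmahl and Zaitsev obtained multidimensional versions, surveyed in [Z]. Zaitsev's constants grow as a power of $D$, and he imposes conditions on the covariances. These results allow unbounded summands.

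**Single sums.** For i.i.d. summands, Eldan, Mikulincer and Zhai [EMZ] proved $\mathcal W_2(S_n,G)\le C\sqrt{D\log 2n}$. Fang, Su, Wang and Wang [FSWW] proved sharp fourth-moment Wasserstein bounds for arbitrary covariance. Ruan [Ru] found one coupling that controls all eigen-coordinates in $L^2$. What is new in Theorem 1(b) is the exponential tail in every direction. In the maximum norm, Yurinskii's coupling has logarithmic dependence on $D$ but an error of order $n^{1/3}$. See [CMU] for this bound and its improvements under higher-order moment matching.

**Distribution functions.** For $d=1$, both parts of Theorem 2 are in [KMT]. Tusnády [T] proved (a) in 1977 for the uniform law on the square. For $d\ge3$, all earlier bounds known to us lose a power of $n$, even for the uniform law. Up to logarithms, Massart [M] and Rio [Ri] obtained $n^{1/2-1/(2d)}$ in the uniform case. Dedecker, Merlevède and Rio [DMR] obtained $n^{1/3}$ for general laws, also in the setting of (b). Beck [Be] proved a lower bound of order $(\log n)^{(d-1)/2}$.

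**VC-type classes.** The Yurinskii method gives the rate $n^{-1/(6+2\nu)}$ up to logarithms [CMU]. Hungarian constructions give faster rates under regularity assumptions on $P$ and $\mathcal F$ [Ri, CY].

We do not treat unbounded summands. We also do not claim that the powers of the logarithms in Theorems 2–4 are optimal.

### 1.3 Method

The core is a coupling of random signs with Gaussians. We spread the effect of each sign over later, still Gaussian, summands on all dyadic scales. A Stein identity along this path gives a diffusion from Gaussians to signs. Its accumulated drift is a sum of a forward and a backward martingale. Two halving arguments then reduce general summands to signs.

Several ideas are borrowed.

- Chatterjee [C] used Stein kernels to prove the KMT theorem for simple random walk.
- The forward–backward decomposition is due to Lyons and Zheng [LZ].
- Our resolvent is a linear version of the self-balancing walk of Alweiss, Liu and Sawhney [ALS].
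- Proposition 7 is an analogue, for signs with a prescribed law, of the prefix balancing theorems of [Ba, KRR].
- Section 5 uses standard square-function and paraproduct arguments.
- The use of $\gamma_2$ follows Matoušek, Nikolov and Talwar [MNT].

We *glue* two couplings that share a variable by making them conditionally independent given that variable. All passages from moment to tail bounds, including (1), use $\mathbb P(|\xi|>e\|\xi\|_p)\le e^{-p}$ and a union bound.

## 2. A triangular matrix and its resolvent

Fix $v_1,\dots,v_n$ in the unit ball of $\mathbb R^D$ and real *times* $t_1,\dots,t_n$, with ties allowed. Let $V$ be the matrix with columns $v_i$. Let $P_{\le t}$ be the coordinate projection of $\mathbb R^n$ onto $\{i:t_i\le t\}$, and define $P_{>t}$ and $P_{\ge t}$ similarly.

A *test vector* is a vector $\ell=P_{\le t}V^\top u$ with $|u|\le1$. Thus $|\ell|_\infty\le1$ and $\langle\ell,y\rangle=\sum_{t_i\le t}y_i\langle u,v_i\rangle$.

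Define
$$T_{ji}=\langle v_j,v_i\rangle\big(1_{\{t_j>t_i\}}+\tfrac12 1_{\{t_j=t_i\}}\big),$$
so that $T+T^\top=V^\top V$. For $r>0$ put
$$L_r=r(r+T)^{-1},\qquad H_r=I-L_r=(r+T)^{-1}T.$$

**Lemma 5.** For every test vector $\ell$, index $i$ and $z\in\mathbb R^n$:

(a) $\|L_r\|\le1$ and $\|H_r\|\le1$;

(b) $|L_r^\top\ell|\le\sqrt{r/2}$;

(c) $|H_re_i|\le(2r)^{-1/2}$ and $|\langle\ell,H_re_i\rangle|\le2$;

(d) $|T^\top z|_\infty^2\le2|z|\,|T^\top z|$.

*Proof.* Part (a) follows from $|(r+T)y|^2\ge r^2|y|^2+|Ty|^2$.

For $P=P_{\le t}$ we have $PT=PTP$. Hence
$$\langle(r+T)y,Py\rangle=r|Py|^2+\tfrac12|VPy|^2.\tag{3}$$
If $z=(r+T)y$, then $\frac12|VPy|^2\le|z||Py|-r|Py|^2\le|z|^2/(4r)$. So $\|VPL_r\|\le\sqrt{r/2}$, which gives (b).

The vector $Te_i$ is the average of $QV^\top v_i$ over $Q\in\{P_{>t_i},P_{\ge t_i}\}$. Both projections satisfy $TQ=QTQ$. Therefore $y=(r+T)^{-1}QV^\top v_i$ satisfies $y=Qy$, and the left side of (3) equals $\langle v_i,VPy\rangle\le|VPy|$. This gives $|VPy|\le2$. With $P=I$ it also gives $r|y|^2\le1/2$. Averaging over $Q$ proves (c).

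Finally, $(T^\top z)_i$ is the average of $\langle v_i,VQz\rangle$, and
$$|VQz|^2=2\langle TQz,Qz\rangle=2\langle Qz,T^\top z\rangle.$$
This proves (d). ∎

## 3. A Stein identity along a path

**Lemma 6.** Let $\epsilon$ be a random sign with mean $\mu$, and put $\xi=\epsilon-\mu$. There is a smooth function $\psi$ on $\mathbb R\times[0,1]$, depending only on $(\mu,\xi)$, whose derivatives of each order are uniformly bounded, with the following two properties. First,
$$|\psi(z,a)|\le C\min(1,z^2+a+\mu^2).\tag{4}$$
Second, let $\Gamma$ be a standard Gaussian vector independent of $\epsilon$. Let $(h_s)_{s\ge0}$ be a piecewise linear path of finite length in the unit ball with $h_s\to0$, and put $Y=\Gamma+\xi h_0$. Then for every bounded smooth $f$ with bounded gradient,
$$\mathbb E[\xi f(Y)]-\mathbb E\langle h_0,\nabla f(Y)\rangle=-\int_0^\infty\mathbb E\big[\psi(\langle h_s,\Gamma\rangle,|h_s|^2)\,\langle\dot h_s,\nabla f(Y)\rangle\big]ds.\tag{5}$$

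*Proof.* Fix an even $\kappa_0\in C_c^\infty(\mathbb R)$ with $\int\kappa_0=1$ and $\int y^2\kappa_0=0$. Fix an odd $\kappa_1\in C_c^\infty(\mathbb R)$ with $\int y\kappa_1=1$. Put $\kappa=\kappa_0-2\mu\kappa_1$ and
$$\chi(z)=\xi\Big(1-\frac{\kappa(z+\xi)}{\varphi(z)}\Big),$$
where $\varphi$ is the standard normal density. Since $|\xi|\le2$, the function $\chi$ and each of its derivatives are uniformly bounded.

Let $\zeta$ be an independent standard normal variable. For bounded $q$,
$$\mathbb E[(\xi-\chi(\zeta))\,q(\zeta+\xi)]=\mathbb E\xi\cdot\int\kappa q=0.\tag{6}$$
Gaussian integration by parts and the identity $\xi^2=1-\mu^2-2\mu\xi$ give
$$\begin{aligned}\mathbb E_\zeta\chi(\zeta)&=0,\\ \mathbb E_\zeta\chi'(\zeta)&=-\xi\int(y-\xi)\kappa(y)\,dy=1-\mu^2,\\ \mathbb E_\zeta\chi''(\zeta)&=-\xi\int\big((y-\xi)^2-1\big)\kappa(y)\,dy=-\xi(2\mu\xi-\mu^2).\end{aligned}$$

Set $\Lambda(z,a)=\mathbb E_\zeta\chi(z+\sqrt{1-a}\,\zeta)$ and $\psi=\partial_z\Lambda-1$. Then $\partial_a\Lambda=-\frac12\partial_z^2\Lambda$, so the derivatives of $\psi$ are bounded. Moreover $\psi(0,0)=-\mu^2$ and $|\partial_z\psi(0,0)|\le C|\mu|$. Taylor's formula gives (4).

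Complete $h_0$ to a unit vector by adding a Gaussian coordinate on which $f$ does not depend. Apply (6) along this unit vector, conditionally on the orthogonal component. Integrating out the added coordinate gives $\mathbb E[\xi f(Y)]=I(0)$, where
$$I(s)=\mathbb E\big[\Lambda(\langle h_s,\Gamma\rangle,|h_s|^2)f(Y)\big].$$
We have $I(\infty)=0$, since $\Lambda(0,0)=0$. Integration by parts in $\Gamma$ gives
$$I'(s)=\mathbb E\big[\langle h_s,\dot h_s\rangle(\partial_z^2\Lambda+2\partial_a\Lambda)f+\partial_z\Lambda\,\langle\dot h_s,\nabla f\rangle\big]=\mathbb E\big[(1+\psi)\langle\dot h_s,\nabla f\rangle\big].$$
Integrating over $s$ proves (5). ∎

## 4. Coupling signs with Gaussians

**Proposition 7.** Let $t_i=i$ and $n_i=n-i+1$. Let $\epsilon_1,\dots,\epsilon_n$ be random signs, and put
$$\mu_i=\mathbb E[\epsilon_i\mid\epsilon_1,\dots,\epsilon_{i-1}],\qquad \xi_i=\epsilon_i-\mu_i.$$
Suppose $\|\mu_i\|_p\le C_0\sqrt{p/n_i}$ for all $i,p$, with $C_0$ an absolute constant. Then $\epsilon$ can be coupled with a standard Gaussian vector $g$ so that
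$$\|\langle\ell,\xi-g\rangle\|_p\le Cp$$
for all test vectors $\ell$ and all $p$.

For independent fair signs, $\xi=\epsilon$.

*Proof.* **Step 1: an interpolation.** Put $A_0=0$. For $j\ge1$ put
$$A_j=L_r\operatorname{diag}(1+T_{ii}/r),\qquad r=2^{j+2}.$$
This matrix is lower triangular with unit diagonal, and $(I-A_j)e_i=(1+T_{ii}/r)P_{>i}H_re_i$. By Lemma 5, for $j\geq 1$,
$$|(I-A_j)e_i|\le2^{-j/2-1},\qquad|A_j^\top\ell|\le2^{j/2+1}.\tag{7}$$

Let $\Gamma=(\Gamma',\Gamma'')$ be standard Gaussian in $\mathbb R^n\times\mathbb R^n$ and independent of $\epsilon$. For $\theta=i-1+\tau$ with $\tau\in[0,1]$, put $\sigma_\tau^2=(1+\tau)/2-\tau^2$ and
$$Y_\theta=2A_1\Gamma'+\sum_{l<i}\xi_le_l+(\tau\xi_i+\sigma_\tau\Gamma''_i)e_i+2^{-1/2}P_{>i}\Gamma''.$$
The definitions agree at integer $\theta$. The endpoints are
$$Y_0=2A_1\Gamma'+\Gamma''/\sqrt2,\qquad Y_n=2A_1\Gamma'+\xi.$$
From now on, $i$ and $\tau$ are the index and fractional part attached to $\theta$.

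**Step 2: the Stein identity.** Define
$$h_0=\big(e_i/2,\ \sqrt2(I-A_1)e_i\big),\qquad h_j=\big(0,\ \sqrt2(I-A_j)e_i\big)\quad(j\ge1),$$
and interpolate linearly between integers. For all $j\ge0$ we have $|h_j|^2\le2^{-j}$, and shifting $\Gamma$ by $h_j$ shifts $Y_\theta$ by $(I-A_j)e_i$.

Apply Lemma 6 to the path $\tau h_s$, conditionally on $\epsilon_1,\dots,\epsilon_{i-1}$. This gives
$$\mathbb E[\xi_if(Y_\theta)]-\tau\,\mathbb E\,\partial_if(Y_\theta)=\mathbb E\langle\tilde m_\theta,\nabla f(Y_\theta)\rangle,\tag{8}$$
where
$$\tilde m_\theta=\sum_{j\ge0}\psi_{\theta,j}(A_{j+1}-A_j)e_i,\qquad\psi_{\theta,j}=\tau\int_j^{j+1}\psi(\tau\langle h_s,\Gamma\rangle,\tau^2|h_s|^2)\,ds.$$
By (4) and the hypothesis on $\mu_i$,
$$\|\psi_{\theta,j}\|_p\le C\min(1,p2^{-j})+C\min(1,p/n_i)\,1_{\{2^j\ge n_i\}}.$$

Put $a_{ij}=\langle\ell,(A_{j+1}-A_j)e_i\rangle$. By (7), $\sum_ia_{ij}^2\le C2^j$. The vector $(A_{j+1}-A_j)e_i$ has at most $n_i$ nonzero coordinates and norm at most $C2^{-j/2}$. Hence $|a_{ij}|\le C\sqrt{n_i2^{-j}}$, and so $\sum_{j:2^j\ge n_i}|a_{ij}|\le C$. Minkowski's inequality now yields the main estimate:
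$$\Big(\int_0^n\|\langle\ell,\tilde m_\theta\rangle\|_p^2\,d\theta\Big)^{1/2}\le C\sum_{j\ge0}2^{j/2}\min(1,p2^{-j})+C\Big(\sum_i\min(1,p/n_i)^2\Big)^{1/2}\le C\sqrt p.\tag{9}$$

**Step 3: a diffusion with the same marginals.** Let $\rho_\theta$ be the density of $Y_\theta$, and let $m_\theta(y)=\mathbb E[\tilde m_\theta\mid Y_\theta=y]$.

The density is a finite mixture of Gaussians with a common covariance, which is at least $4A_1A_1^\top\succ0$. The posterior probabilities of $\epsilon$ are normalized exponentials of affine functions of $y$. Given $\epsilon$ and $Y_\theta=y$, the variable $\langle h_s,\Gamma\rangle$ is Gaussian, with mean affine in $y$ and variance independent of $y$. The coefficients are smooth in $\tau$, uniformly in $s$.

It follows that $\rho$ and $m$ are smooth on each slab $[i-1,i]\times\mathbb R^n$. The function $m$ and its spatial derivatives are bounded, and $\nabla\log\rho$ has at most linear growth. We use these facts only qualitatively.

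For $f\in C_c^\infty$, apply (8) to $\partial_if$ to obtain
$$\frac d{d\theta}\mathbb Ef(Y_\theta)=\mathbb E[\xi_i\partial_if]+(\tfrac14-\tau)\mathbb E\,\partial_i^2f=\tfrac14\mathbb E\,\partial_i^2f+\mathbb E\langle m_\theta,\nabla\partial_if\rangle.$$
Equivalently,
$$\partial_\theta\rho=\tfrac14\partial_i^2\rho-\operatorname{div}(b\rho),\qquad b=-\partial_im-m\,\partial_i\log\rho.\tag{10}$$
The drift $b$ is smooth on each slab and has at most linear growth. Take an independent scalar Brownian motion $B$ and solve
$$dU_\theta=b_\theta(U_\theta)\,d\theta+2^{-1/2}e_i\,dB_\theta,\qquad U_0=Y_0.$$

Write $\hat U_s=U_{n-s}$ and $\beta_s=B_{n-s}-B_n$. We claim that $U_\theta$ has density $\rho_\theta$, and that
$$\hat B_s=\beta_s-2^{-1/2}\int_{n-s}^n\partial_i\log\rho_\theta(U_\theta)\,d\theta\tag{11}$$
is a Brownian motion in the filtration generated by $U_n$ and $\beta$. Note that $\hat U$ is adapted to this filtration. The claim is the usual time reversal of a diffusion [HP], and we prove it directly.

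For each fixed path $B$, the map $U_0\mapsto U_n$ is a diffeomorphism with Jacobian $\exp\int_0^n\operatorname{div}b_\theta(U_\theta)\,d\theta$. Let $\mathbb Q$ be the law under which $U_n$ has density $\rho_n$ and $\beta$ is an independent Brownian motion. By change of variables, $d\mathbb P/d\mathbb Q=\mathcal E_n$, where
$$\mathcal E_s=\frac{\rho_{n-s}(\hat U_s)}{\rho_n(\hat U_0)}\exp\Big(-\int_{n-s}^n\operatorname{div}b_\theta(U_\theta)\,d\theta\Big).$$
Since $d\hat U=-b\,ds+2^{-1/2}e_i\,d\beta$, Itô's formula and (10) give
$$d\mathcal E=2^{-1/2}\mathcal E\,\partial_i\log\rho\,d\beta.$$
Thus $\mathcal E$ is a positive local martingale under $\mathbb Q$ with $\mathcal E_0=1=\mathbb E_{\mathbb Q}\mathcal E_n$. It is therefore a martingale. So $U_n$ has density $\rho_n$ under $\mathbb P$ too, and Girsanov's theorem shows that (11) is a Brownian motion. The same argument on $[0,\theta]$ identifies the law of $U_\theta$.

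**Step 4: the drift is small.** Put $f_\theta=\langle\ell,m_\theta\rangle$. Comparing left and right Riemann sums on each unit interval gives
$$\int_0^nf_\theta(U_\theta)\,dB_\theta+\int_0^nf_{n-s}(\hat U_s)\,d\beta_s=-2^{-1/2}\int_0^n\partial_if_\theta(U_\theta)\,d\theta,$$
because the left side is minus the covariation of $f(U)$ and $B$. With (10) and (11), this becomes
$$\int_0^n\langle\ell,b_\theta(U_\theta)\rangle\,d\theta=\sqrt2\Big(\int_0^nf_\theta(U_\theta)\,dB_\theta+\int_0^nf_{n-s}(\hat U_s)\,d\hat B_s\Big).\tag{12}$$

For continuous martingales, the Burkholder–Davis–Gundy inequality holds with constant $C\sqrt p$ [D]. So each stochastic integral in (12) has $L^p$ norm at most $C\sqrt p\,(\int\|f_\theta(U_\theta)\|_p^2\,d\theta)^{1/2}$. Since $U_\theta$ has the law of $Y_\theta$, conditional Jensen and (9) bound this by $Cp$.

The variables $g_i=(\Gamma_i''+B_i-B_{i-1})/\sqrt2$ are independent and standard normal, and
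$$U_n=2A_1\Gamma'+g+\int_0^nb_\theta(U_\theta)\,d\theta.$$
Since $U_n$ has the law of $Y_n$, we can extend the probability space and write $U_n=2A_1\tilde\Gamma+\xi$. Here $\tilde\Gamma$ is standard Gaussian and $\xi$ comes from a copy of the sign sequence. Then
$$\xi-g=2A_1(\Gamma'-\tilde\Gamma)+\int_0^nb_\theta(U_\theta)\,d\theta.$$
Tested against $\ell$, the first term has $L^p$ norm at most $C\sqrt p$ by (7), and the second at most $Cp$. ∎

We also need *balanced signs*. For even $n$, this means that $\epsilon$ is uniform on $\{\epsilon\in\{\pm1\}^n:\sum\epsilon_i=0\}$. They can be generated by choosing a uniform perfect matching and giving each pair opposite signs, independently over pairs. Conditioning on the matching shows that
$$\mathbb Ee^{\langle a,\epsilon\rangle}\le e^{|a|^2}\qquad(a\in\mathbb R^n).\tag{13}$$

**Corollary 8.** For arbitrary times, balanced signs can be coupled with a standard Gaussian vector $g$ so that
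$$\|\langle\ell,\epsilon-g+\bar g\mathbf 1\rangle\|_p\le Cp$$
for all test vectors $\ell$ and all $p$. Here $\bar g=n^{-1}\sum g_i$.

*Proof.* After ordering the indices by time, it suffices to treat $t_i=i$. We have $\mu_i=n_i^{-1}\sum_{j\ge i}\epsilon_j$, so (13) gives the hypothesis of Proposition 7. Also $\mu_{i+1}=\mu_i-\xi_i/(n-i)$ and $\xi_n=0$. Hence
$$\epsilon=\sum_{i<n}\xi_iw_i,\qquad w_i=e_i-\frac1{n-i}\sum_{j>i}e_j.$$

Put $\bar v_i=(n-i)^{-1}\sum_{j>i}v_j$ and $\bar v_n=0$. For $\ell=P_{\le k}V^\top u$ and $i<n$,
$$\langle\ell,w_i\rangle=1_{\{i\le k\}}\Big(\langle u,v_i-\bar v_i\rangle+\frac{n-k}{n-i}\langle u,\bar v_k\rangle\Big).$$
Apply Proposition 7 to the vectors $\frac13(v_i-\bar v_i,1)\in\mathbb R^{D+1}$, and call the resulting Gaussian vector $g'$. For $i\le k$, the weights $(n-k)/(n-i)$ are monotone and lie in $[0,1]$. Summation by parts therefore gives
$$\Big\|\sum_{i<n}(\xi_i-g_i')\langle\ell,w_i\rangle\Big\|_p\le Cp.$$

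The $w_i$ form an orthogonal basis of $\mathbf 1^\perp$, with $|w_i|^2=1+1/(n-i)$. So $\sum_{i<n}g_i'w_i/|w_i|$ can be written as $g-\bar g\mathbf 1$ with $g$ standard Gaussian. Since $|\langle\ell,w_i\rangle|\le2$, normalizing the $w_i$ adds a Gaussian error of variance at most $\sum_{i<n}(n-i)^{-2}\le C$. ∎

## 5. Halving a Gaussian sum

The next result compares a Gaussian sum over a random half of the vectors with a Gaussian sum over all of them.

**Proposition 9.** Let the times be arbitrary, and let $\eta\in\{\pm1\}^n$ be a random vector satisfying (13). One can construct standard Gaussian vectors $g$ and $g^*$, each independent of $\eta$, such that for all test vectors $\ell$ and all $p$,
$$\Big\|\sum_i\ell_i\big(\sqrt{1+\eta_i}\,g_i-g_i^*\big)\Big\|_p\le C\Big(p+\sqrt{p\log(2+|\ell|^2)}\Big).$$
If all times are equal, the bound is $Cp$.

*Proof.* For $j\ge0$ put
$$K_j=I-H_{2^j}^2,\qquad\Delta_j=K_{j+1}-K_j,\qquad\bar K_j=(K_j+K_{j+1})/2.$$
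Then $K_j\to I$ geometrically. With $J=\operatorname{diag}(\eta)$, define
$$M=\tfrac12K_0JK_0^\top+\sum_{j\ge0}\bar K_jJ\Delta_j^\top.$$
Telescoping $K_jJK_j^\top$ gives $M+M^\top=J$. Therefore
$$(I+M)(I+M)^\top=I+J+MM^\top.$$
Conditionally on $\eta$, we can thus construct standard Gaussian vectors with $(I+M)g^*=(I+J)^{1/2}g+Mg^{**}$. The quantity to be bounded equals $\langle M^\top\ell,g^*-g^{**}\rangle$.

Put $a_j=\bar K_j^\top\ell$. Then
$$M^\top\ell=\tfrac12K_0JK_0^\top\ell+\Pi\eta,\qquad\Pi=\sum_{j\ge0}\Delta_j\operatorname{diag}(a_j).$$
We have $I-H_r^2=L_r(I+H_r)=I-H_r+L_rH_r$. So Lemma 5 gives $|K_0JK_0^\top\ell|\le C$ and
$$|a_j|\le C\min(2^{j/2},|\ell|),\qquad|a_j|_\infty\le C.\tag{14}$$
By (13) and Gaussian concentration,
$$\|\langle\Pi\eta,g^*\rangle\|_p\le C\sqrt p\,\big\||\Pi^\top g^*|\big\|_p\le C\big(\sqrt p\,\|\Pi\|_{\rm HS}+p\|\Pi\|\big).$$
The same holds for $g^{**}$. It remains to bound the operator and Hilbert–Schmidt norms of $\Pi$.

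We have $\Delta_j=\delta(2^{-j}T)$, where
$$\delta(z)=z\delta_1(z),\qquad\delta_1(z)=\frac{z(3+2z)}{(1+z)^2(2+z)^2}.$$
On $\operatorname{Re}z\ge0$, both functions have modulus at most $C\min(|z|,|z|^{-1})$.

Since $T+T^\top\succeq0$, von Neumann's inequality gives $\|q(T^\top)\|\le\sup_{\operatorname{Re}z\ge0}|q(z)|$ for every rational $q$ bounded on that half-plane. Apply it to the finite sums $\sum_j\pm\delta(2^{-j}z)$ and $\sum_j\pm\delta_1(2^{-j}z)$, and average over the signs. For a unit vector $y$ this gives
$$\sum_jc_j^2\le C,\qquad\text{where }c_j^2=|\delta(2^{-j}T^\top)y|^2+|\delta_1(2^{-j}T^\top)y|^2.$$
Put $y_j=\Delta_j^\top y$. Lemma 5(d), applied with $z=2^{-j}\delta_1(2^{-j}T^\top)y$, gives the second of the bounds
$$|y_j|\le c_j,\qquad|y_j|_\infty\le2^{-j/2}c_j.\tag{15}$$

Now $(\Pi^\top y)(i)=\sum_ja_j(i)y_j(i)$. By (14) and (15),
$$|\Pi^\top y|^2\le2\sum_{j\le k}|a_j|\,|y_j|\,|a_k|_\infty|y_k|_\infty\le C\sum_{j\le k}2^{(j-k)/2}c_jc_k\le C.$$
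Thus $\|\Pi\|\le C$.

Cauchy–Schwarz and (15) also give $|(\Pi^\top y)(i)|^2\le C\sum_j2^{-j}a_j(i)^2$. Take the supremum over $y$, and then sum over $i$:
$$\|\Pi\|_{\rm HS}^2\le C\sum_j2^{-j}|a_j|^2\le C\log(2+|\ell|^2).$$

If all times are equal, then $T=V^\top V/2$, and $\ell$ is $0$ or $V^\top u$. Diagonalizing $VV^\top$ gives
$$\sum_j2^{-j}|a_j|^2\le C\sum_j2^{-j}|L_{2^j}\ell|^2\le C\sup_{\lambda\ge0}\sum_j\frac{2^j\lambda}{(2^j+\lambda/2)^2}\le C.\qquad∎$$

## 6. General summands

In this section $m$ runs over $1,2,4,\dots$. We use the following *chain principle*. Let finite-dimensional random vectors $R_m$ converge in law to $R_\infty$. Suppose $R_m$ and $R_{2m}$ can be coupled with
$$\|\lambda(R_m-R_{2m})\|_p\le e_m(\lambda,p)$$
for all $p$ and all $\lambda$ in a family of linear functionals. Then $R_1$ and $R_\infty$ can be coupled with the bound $\sum_me_m(\lambda,p)$.

To see this, glue finitely many of the couplings and pass to a weak subsequential limit. The $L^p$ norms are lower semicontinuous under weak convergence.

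The same limiting argument lets us assume that the summands take finitely many values: replace them by conditional expectations on finite partitions. No measurability issue then arises when we apply Sections 4 and 5 conditionally.

### 6.1 Proof of Theorem 1

Use the times $t_i=i$ for part (a), and equal times for part (b). The functionals are $\lambda(y)=\sum_{t_i\le t}\langle u,y_i\rangle$ with $|u|\le1$. Put $\omega(p,s)=p+\sqrt{p\log(2+s)}$ in case (a), and $\omega(p,s)=p$ in case (b). In both cases
$$\sum_mm^{-1/2}\omega(p,2ms)\le C\omega(p,s).\tag{16}$$

**Step 1: symmetric summands.** Let $w=(w_i)$ be any finite family of independent, finitely valued vectors in the unit ball. Give them deterministic times, all equal in case (b). Let $\epsilon_i$ be independent fair signs, independent of $w$.

We claim that there are independent $Z_i\sim N(0,\mathbb Ew_iw_i^\top)$, with $Z$ *independent of $w$*, such that
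$$\|\lambda((\epsilon_iw_i)_i-Z)\|_p\le C\omega(p,s),\qquad s=\operatorname{Var}\lambda(Z).\tag{17}$$

Take independent copies $w^1=w,w^2,\dots$ and independent standard normal variables $g_i^a$. Put
$$W_m=\Big(m^{-1/2}\sum_{a\le m}g_i^aw_i^a\Big)_i.$$
Order the indices by time and apply Proposition 7 conditionally on $w$. This couples $(\epsilon_iw_i)_i$ with $W_1$ at cost $Cp$. By the law of large numbers, $(w^1,W_m)$ converges in law to $(w^1,Z)$ with independent components. It remains to couple $(w^1,W_m)$ with $(w^1,W_{2m})$, keeping the first components equal.

Take a copy $(\tilde w_i^a)_{a\le2m}$ of the array. For $a\le m$, take independent fair signs $\eta_i^a$, and put $\eta_i^{a+m}=-\eta_i^a$. These signs satisfy (13). Define $(w_i^a)$ by swapping $\tilde w_i^a$ and $\tilde w_i^{a+m}$ whenever $\eta_i^a=-1$. This array has the correct law. For each $i$, its first $m$ entries are the $\tilde w_i^a$ with $\eta_i^a=1$.

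Apply Proposition 9 conditionally on $\tilde w$, giving $\tilde w_i^a$ the time $t_i$. Conditionally on $(\tilde w,\eta)$, the vectors
$$\Big((2m)^{-1/2}\sum_{a\le2m}\sqrt{1+\eta_i^a}\,g_i^a\tilde w_i^a\Big)_i\qquad\text{and}\qquad\Big((2m)^{-1/2}\sum_{a\le2m}g_i^{*a}\tilde w_i^a\Big)_i$$
have the laws of $W_m$ and $W_{2m}$ given $(w_i^a)$.

The test vector corresponding to $\lambda$ has $\mathbb E|\ell|^2=2ms$. By Markov's inequality, $\log(2+|\ell|^2)$ exceeds $\log(2+2ms)+x$ with probability at most $e^{-x}$. So the unconditional cost of this coupling is at most $Cm^{-1/2}\omega(p,2ms)$. The chain principle and (16) prove (17).

**Step 2: removing symmetry.** Let $X^1,X^2,\dots$ be independent copies of $X=(X_i)_i$. Let $Z$ be an independent centred Gaussian vector with the covariance of $X$. Put
$$R_m=\frac1m\sum_{a\le m}X^a+\sqrt{1-1/m}\,Z.$$
Then $R_1$ has the law of $X$, and $R_m\to Z$ in law.

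Let $w_i^a=(X_i^a-X_i^{a+m})/2$ for $a\le m$. Swapping each pair independently shows that $R_m$ has the law of
$$\frac1{2m}\sum_{a\le2m}X^a+\frac1m\Big(\sum_{a\le m}\epsilon_i^aw_i^a\Big)_i+\sqrt{1-1/m}\,Z.$$
Use Step 1 to replace the $\epsilon_i^aw_i^a$ by independent Gaussian vectors with covariances $\frac12\operatorname{Cov}X_i$. After gluing along $w$, these Gaussians are independent of all the $X^a$. Since
$$\frac1{2m}+1-\frac1m=1-\frac1{2m},$$
the resulting vector has the law of $R_{2m}$. The cost is at most $Cm^{-1}\omega(p,m\operatorname{Var}\lambda(X))$. The chain principle and (16) prove both parts of Theorem 1. ∎

### 6.2 Random times

**Theorem 10.** Let $(t_a,X_a)$, $a\ge1$, be i.i.d., where $t_a$ takes values in a finite subset of $\mathbb R$ and $X_a$ lies in the unit ball of $\mathbb R^D$. For $s$ in that finite set, put
$$\phi_a(s)=X_a1_{\{t_a\le s\}}-\mathbb E[X_a1_{\{t_a\le s\}}],\qquad S=\sum_{a\le n}\phi_a.$$
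Then $S$ can be coupled with a centred Gaussian process $G$ of the same covariance so that, for all unit vectors $u$, all $s$ and all $p$,
$$\|\langle u,S(s)-G(s)\rangle\|_p\le C\big(p+\sqrt{p\log 2n}\big).$$

*Proof.* With independent standard normal variables $g_a$, put
$$R_m=\frac1m\sum_{a\le mn}\phi_a+\frac{\sqrt{m-1}}m\sum_{a\le mn}g_a\phi_a.$$
Then $R_1=S$, and $R_m\to G$ in law.

Let $N=2mn$ and $b_m^2=(m-1)/(2m^2)$. With independent balanced signs $\epsilon\in\{\pm1\}^N$, the vector $R_m$ has the law of
$$R=\frac1{2m}\sum_{a\le N}(1+\epsilon_a)\phi_a+b_m\sum_{a\le N}\sqrt{1+\epsilon_a}\,g_a\phi_a.$$

Condition on the sample, and use the vectors $v_a=(X_a,1)/\sqrt2$ with times $t_a$. Corollary 8 gives a Gaussian vector $g'$. Proposition 9 with $\eta=\epsilon$ gives $g$ and $g^*$. Glue these couplings along the sample and $\epsilon$.

The conditional law of $g^*$ depends on neither the sample nor $\epsilon$. So $g^*$, $g'$ and the sample are independent. Since $(2m)^{-2}+b_m^2=(2m-1)/(2m)^2$, the vector
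$$R'=\frac1{2m}\sum_{a\le N}(1+g_a')\phi_a+b_m\sum_{a\le N}g_a^*\phi_a$$
has the law of $R_{2m}$.

The vector $(\langle u,\phi_a(s)\rangle)_a$ is $\sqrt2$ times a difference of two test vectors. The second test vector uses the last coordinate of $v_a$ and accounts for the centring. By independence and Hoeffding's inequality, the extra term from Corollary 8 satisfies
$$\Big\|\bar g'\sum_{a\le N}\langle u,\phi_a(s)\rangle\Big\|_p\le C\sqrt{p/N}\,\sqrt{pN}=Cp.$$
Corollary 8 and Proposition 9 therefore give
$$\|\langle u,R(s)-R'(s)\rangle\|_p\le Cm^{-1/2}\big(p+\sqrt{p\log(2mn)}\big).$$
The chain principle completes the proof. ∎

## 7. Applications

### 7.1 Proof of Theorem 2

Every random vector is, in law, the image under its marginal quantile functions of a vector $U$ with uniform marginals. So we may assume that $F$ is the distribution function of such a $U\in(0,1]^d$.

Let $q=\lceil\log_2n\rceil$, and consider the grid of mesh $2^{-q}$ in $[0,1]^d$. For $y\in(0,1]$, let $\Phi(y)=(1_{\{y\in I\}})_I$. Here $I$ runs over the left-open dyadic intervals of length at least $2^{-q}$, so $|\Phi(y)|^2=q+1$.

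For a grid value $s$, the interval $(0,s]$ is a disjoint union of at most $q+1$ such intervals. Hence
$$1_{\{y\le s\}}=\langle u_s,\Phi(y)\rangle\qquad\text{with }|u_s|^2\le q+1.$$

For (a), apply Theorem 10 with time equal to $U^1$ rounded up to the grid, and with
$$X=(q+1)^{-(d-1)/2}\,\Phi(U^2)\otimes\dots\otimes\Phi(U^d).$$
Test against $u_{s_2}\otimes\dots\otimes u_{s_d}$ at time $s_1$. At every grid point the error has $L^p$ norm at most $C(q+1)^{d-1}(p+\sqrt{p\log2n})$.

For (b), apply Theorem 1(a) to the centred versions of the vectors $\frac12(q+1)^{-d/2}\bigotimes_{j\le d}\Phi(U_i^j)$. This gives the same bound for every $k$, with the factor $(q+1)^d$ in place of $(q+1)^{d-1}$.

There are at most $(3n)^d$ grid points. Taking $p=C(d\log n+x)$ proves both assertions on the grid. Use conditional distributions to extend the grid variables to the full sample and the full bridges.

It remains to control the oscillation between grid points. Let $t^-$ be $t$ rounded down to the grid. The set $\{U\le t\}\setminus\{U\le t^-\}$ is covered by $d$ grid slabs, each of probability at most $1/n$. The number $\mathcal N$ of sample points in a slab satisfies $\mathbb Ee^{\mathcal N}\le e^{e-1}$, and there are at most $2dn$ slabs. So, outside an event of probability $e^{-x}$,
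$$\max_{k\le n}\sup_t\big|k(F_k-F)(t)-k(F_k-F)(t^-)\big|\le C_d(\log n+x).$$

For the bridges, $\mathbb E(\mathbb B(s)-\mathbb B(t))^2\le\sum_j|s_j-t_j|$. Dudley's entropy bound, Gaussian concentration and a union bound over $k$ give
$$\max_{k\le n}\sup_t\Big|\sum_{i\le k}\big(\mathbb B_i(t)-\mathbb B_i(t^-)\big)\Big|\le C_d\sqrt{\log n+x}$$
outside an event of probability $e^{-x}$. The same bound holds for $\sqrt n\,\mathbb B$. Combine the three events and replace $x$ by $x+\log3$. ∎

### 7.2 Proof of Theorem 3

Choose a nearly optimal factorization, and project $\Phi$ onto the span of the $u_f$. Then $\Phi(y)$ is a linear function of $(f(y))_f$, so it is measurable and finite-dimensional. Apply Theorem 1(b) to
$$X_i=\frac{\Phi(Y_i)-\mathbb E\Phi(Y_i)}{2\sup|\Phi|},$$
and take a union bound over $f$. This proves the upper bound. Estimate (2) follows because the coordinate functions on $[-1,1]^D$ have $\gamma_2\le\sqrt D$.

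For the converse we may assume $\gamma_2(\mathcal F)>0$. We use the following theorem of [MNT]: a nonzero matrix with $N$ rows has, for some $k$, a $k\times k$ submatrix $M$ with
$$|\det M|^{1/k}\ge c\gamma_2/\log 2N.$$
Apply it to the matrix $(f(y))_{f,y}$. Take the uniform law on the $k$ selected points and the common zero.

The $k$ selected coordinates of $S$ lie in a translate of the lattice $M\mathbb Z^k$. Those of $G$ have the law of $\sqrt n$ times a fixed nondegenerate Gaussian vector. As $n\to\infty$, they become uniform modulo the lattice in total variation. Hence every coupling satisfies
$$\mathbb P(|S-G|_\infty\le\delta)\le(2\delta)^k/|\det M|+o(1).$$
Take $\delta=|\det M|^{1/k}/8$. ∎

### 7.3 The upper bound in Theorem 4

We first show that every subclass $\mathcal F_0$ with $N$ elements satisfies
$$\gamma_2(\mathcal F_0)\le C_{A,\nu}N^{(1/2-1/\nu)_+}\qquad(\nu\ne2).\tag{18}$$

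By compactness of the possible vectors $(u_f)$, it suffices to consider finitely many points $y$. For a finite matrix $M$, the norm $\gamma_2(M)$ is the maximum trace norm of
$$\operatorname{diag}(\pi)^{1/2}M\operatorname{diag}(Q)^{1/2}$$
over probability vectors $\pi,Q$ [LSS].

Let $s_1\ge s_2\ge\dots$ be the singular values of this weighted matrix, so that $\sum s_j^2\le1$. The covering assumption places all rows of $M$ within $L^2(Q)$ distance $Ak^{-1/\nu}$ of a $k$-dimensional subspace. Hence
$$\sum_{j>k}s_j^2\le A^2k^{-2/\nu},\qquad\text{and so}\qquad\sum_{k<j\le2k}s_j\le Ak^{1/2-1/\nu}.$$
Summing over dyadic $k\le N$ proves (18).

Now take an $\varepsilon$-net $\mathcal F_0\subset\mathcal F$ in $L^2(P)$ with $N\le(2A/\varepsilon)^\nu$. Couple on the net by Theorem 3, and extend by conditional distributions.

The local maximal inequality for VC-type classes [CCK, Corollary 5.1] gives
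$$\mathbb E\sup_{\|f-f'\|_{L^2(P)}\le\varepsilon}|\alpha_n(f-f')|\le C_{A,\nu}\Big(\varepsilon\sqrt{\log(e/\varepsilon)}+n^{-1/2}\log(e/\varepsilon)\Big).$$
Dudley's bound gives the same estimate for $G_P$. The total expected error is therefore at most
$$C_{A,\nu}\Big(n^{-1/2}\varepsilon^{-(\nu/2-1)_+}\log(e/\varepsilon)+\varepsilon\sqrt{\log(e/\varepsilon)}\Big).$$
Take $\varepsilon=(\log n/n)^{1/\nu}$ if $\nu>2$, and $\varepsilon=n^{-1/2}$ if $\nu<2$. ∎

### 7.4 Sharpness of (2) and Theorem 4

Let $P$ be uniform on $[0,1]$, and let $f_1,f_2,\dots$ be the Walsh functions. Let $N$ be a power of two with $2\le N\le n$. The first $N$ Walsh functions form a Hadamard matrix on the $N$ dyadic cells $I$ of length $1/N$. By Parseval's identity, every coupling satisfies
$$\max_{j\le N}|(\alpha_n-G_P)(f_j)|\ge\Big(\sum_I(\alpha_n-G_P)(1_I)^2\Big)^{1/2}\ge N^{-1/2}\sum_I|(\alpha_n-G_P)(1_I)|.$$

The variable $\sqrt n\,\alpha_n(1_I)$ lies in a fixed translate of $\mathbb Z$. The variable $\sqrt n\,G_P(1_I)$ is normal with variance at least $1/2$. So their expected distance is at least $c$, and
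$$\mathbb E\max_{j\le N}|(\alpha_n-G_P)(f_j)|\ge c\sqrt{N/n}.$$
This shows that (2) is sharp up to the logarithm.

For $\nu>2$, the class $\{j^{-1/\nu}f_j:j\ge1\}$ has covering numbers at most $\varepsilon^{-\nu}+1\le(2/\varepsilon)^\nu$. Taking $n/2<N\le n$ shows that every coupling has expected error at least $cn^{-1/\nu}$ on this class. This completes the proof of Theorem 4. ∎
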